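\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,theorem}

\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\oct}{\mathbb{O}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tk}{\tilde\kappa}
\newcommand{\pf}{\noindent{\em Proof} --- }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\title{Constant mean curvature tori, isotropic tori\\ and Runge approximation.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

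We determine which simply connected surfaces of constant mean curvature are limits of closed tori. The question arises from Khemar's work \cite{Kh}. A conformal immersion $X$ into the octonions $\oct$ satisfies $X_y=\rho\cdot X_x$ for a unique map $\rho$ into $S^6$, and is called $\rho$-harmonic when $\rho$ is harmonic. Khemar showed that these surfaces form an integrable system and can be produced from holomorphic potentials. The system contains three classical families: the Hamiltonian stationary Lagrangian surfaces of $\C^2=\h$, the surfaces of constant mean curvature (CMC) of $\R^3=\mathrm{Im}\,\h$ and, by the theorem of Ruh and Vilms, the CMC surfaces of $S^3\subset\h$.

Locally there are as many solutions as holomorphic functions. Tori appear to be much scarcer. The first CMC tori of $\R^3$ were found by Wente \cite{We}. Every CMC torus is of finite type, that is, comes from an algebraic curve, and this curve must satisfy transcendental closing conditions (cf. \cite{PSt}, \cite{Hi}, \cite{Bo}). One would like to know how much these conditions restrict the shape of a piece of the surface.

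One restriction is evident. On a torus the Hopf differential is a constant multiple of $dz^2$, where $z$ is a global coordinate on the universal cover. We prove that there is no other (Theorem~\ref{main}):
\begin{quote}\em
A conformal CMC immersion of a simply connected non-compact Riemann surface into $\R^3$ or $S^3$ is a smooth limit, on compact sets, of pieces of immersed CMC tori if and only if its Hopf differential is zero or is the square of the differential of an injective holomorphic function. Except for minimal surfaces of $\R^3$, the tori can be given the same mean curvature as the surface.
\end{quote}
In particular every CMC surface of $\R^3$ is, near any point which is not an umbilic, a limit of closed CMC tori. Near such a point, every minimal surface of $S^3$ is a limit of minimal tori.

Earlier work on the abundance of tori concerns their spectral curves. Ercolani, Kn\"orrer and Trubowitz \cite{EKT} and Jaggy \cite{Ja} found tori in $\R^3$ of all spectral genera $g\geq2$ by opening small handles. Carberry \cite{Ca} treated minimal tori of $S^3$. Closest to us are two papers of Carberry and Schmidt. They show that the curves of CMC tori of $S^3$ are dense among the spectral curves of a given genus \cite{CS1}, whereas those of tori of $\R^3$ lie in a proper subvariety and are dense in its top-dimensional part \cite{CS2}. So in $\R^3$ there is an obstruction in each genus. We will see that it disappears when the genus is raised by two.

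Section~1 recalls the Weierstrass representation of \cite{DPW}. In Section~2 we show that surfaces of finite type are dense on every simply connected plane domain. For this we truncate a divergent formal Killing field near its smallest term, as is done in averaging theory, and work on a circle whose radius tends to zero. (Loop groups on small circles were used to study dressing orbits in \cite{BP}.)

Section~3 deals with the closing conditions. It follows the deformation method of \cite{GS}, \cite{CS1}, \cite{CS2}, and we prove the version we need, with prescribed mean curvature. In Section~4 we remove the obstruction in $\R^3$ by inserting into the spectral curve a small copy of the elliptic curve of Euler's figure-eight elastica. For the round cylinder this degeneration is known from the study of genus two (cf. \cite{Ab}, \cite{CKKS1}); here it is carried out on a general curve. Section~5 contains the main theorem.

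In Section~6 we return to the isotropic surfaces. We prove the corresponding theorem for Hamiltonian stationary Lagrangian surfaces, and for the $\rho$-harmonic surfaces of $\oct$ which are isotropic for five of the seven symplectic forms. For the larger classes of \cite{Kh} we leave the question open.

\section{CMC surfaces and loop groups}

\subsection{Definitions}

Let $\M$ be $\R^3$ or $S^3$, of curvature $c=0$ or $1$. Let $X$ be a conformal immersion into $\M$ with constant mean curvature $H\geq 0$ and fundamental forms $\mathrm I$, $\mathrm{II}$. We normalize its holomorphic Hopf differential $Q$ by $\mathrm{II}-H\,\mathrm I=-4\,\mathrm{Re}\,Q$. If $\mathrm I=4e^{2w}|dz|^2$ and $Q=q\,dz^2$, the Gauss equation is
\begin{equation}\label{gauss}
w_{z\bar z}+(c+H^2)e^{2w}-|q|^2e^{-2w}=0 .
\end{equation}
By Bonnet's theorem, on a simply connected domain the data $(w,q,H)$ define $X$ up to an isometry of $\M$. Suppose that the constants $q_n,H_n$ converge and that the solutions $w_n$ converge locally uniformly. By elliptic regularity, the immersions then converge in $C^\infty_{loc}$ after isometries. So we only have to approximate conformal factors uniformly.

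\begin{defi}\label{limit}
Let $\Sigma$ be a simply connected non-compact Riemann surface. A CMC immersion $X\colon\Sigma\to\M$ is a \textbf{limit of tori} if there are discs $\Sigma_n$ exhausting $\Sigma$, injective holomorphic maps $\varphi_n\colon\Sigma_n\to\C/\Gamma_n$ into compact tori, and conformal CMC immersions $X_n\colon\C/\Gamma_n\to\M$, such that $X_n\circ\varphi_n\to X$ in $C^\infty_{loc}$. A quadratic differential on $\Sigma$ is \textbf{univalent} if it equals $d\varphi^2$ with $\varphi\colon\Sigma\to\C$ holomorphic and injective.
\end{defi}

Until Section~5 we fix $H$ with $c+H^2>0$, and we put $k=(c+H^2)^{-1/2}$.

\subsection{Weierstrass representation}

Our loops are $2\times2$ matrix functions of $\zeta$ on a circle centred at $0$. They are all twisted: the diagonal entries are even in $\zeta$ and the other two are odd. A loop is \emph{positive} if it extends holomorphically and invertibly inside the circle; its value at $0$ is then diagonal. We put $\lambda=\zeta^2$ and $\sigma=\mathrm{diag}(1,-1)$.

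We use two facts from \cite{PS} and \cite{DPW}, for $SL_2(\C)$-valued loops of Sobolev class $H^1$ on $S^1$.
\begin{description}
\item[(I)] Every loop factors uniquely and smoothly as $FB$, with $F$ unitary, $B$ positive and $B(0)=\mathrm{diag}(e^{\omega/2},e^{-\omega/2})$, $\omega\in\R$.
\item[(II)] If $F$ is the extended frame of a harmonic map from a simply connected plane domain to $S^2$, there is a smooth family $B(z)$ of positive loops such that $FB$ is holomorphic in $z$.
\end{description}
Let $D\ni0$ be a simply connected plane domain. A \emph{potential} on $D$ is a traceless loop
$$\eta=\zeta^{-1}A+P(z,\zeta),\qquad A=\begin{pmatrix}0&A_{12}\\A_{21}&0\end{pmatrix}\ \text{constant and invertible},$$
where $P$ is holomorphic in $z$ and contains no negative powers of $\zeta$. Solve $\Phi'=\Phi\eta$, $\Phi(0)=I$, and factor $\Phi=FB$. On $S^1$ we have
\begin{equation}\label{frame}
F^{-1}dF=U\,dz-U^*d\bar z,\qquad
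U=\tfrac12\omega_z\,\sigma+\zeta^{-1}\begin{pmatrix}0&A_{12}e^{\omega}\\A_{21}e^{-\omega}&0\end{pmatrix}.
\end{equation}
Identify $\R^3$ with $\mathfrak{su}(2)$ and $S^3$ with $SU(2)$, the squared norm being the determinant. When $\M=S^3$, write $H=\cot2\theta$ with $0<\theta\leq\pi/4$, and put $\lambda_*=e^{4i\theta}$. The formulas of Sym and Bobenko (cf. \cite{Bo}) are
\begin{equation}\label{sym}
\begin{array}{ll}
X=k\left(i\zeta\,\partial_\zeta F\,F^{-1}+\frac i2F\sigma F^{-1}\right)\big|_{\zeta=1}&\text{in }\R^3,\\[2mm]
X=F|_{\zeta=e^{2i\theta}}\ e^{i\theta\sigma}\ F^{-1}|_{\zeta=1}&\text{in }S^3 .
\end{array}
\end{equation}
Differentiating with (\ref{frame}) shows that $X$ is a conformal immersion of mean curvature $H$, with
\begin{equation}\label{data}
\mathrm I=4k^2e^{2u}|dz|^2,\qquad u=\omega+\log|A_{12}|,\qquad Q=k\epsilon\,A_{12}A_{21}\,dz^2 .
\end{equation}
Here $\epsilon=1$ in $\R^3$ and $\epsilon=e^{-2i\theta}$ in $S^3$. When $A_{12}A_{21}=1$, equation (\ref{gauss}) becomes
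\begin{equation}\label{sinh}
u_{z\bar z}+2\sinh 2u=0 .
\end{equation}

Conversely, every solution $u$ of (\ref{sinh}) on $D$ comes from a potential with $A_{12}A_{21}=1$. Indeed, integrate (\ref{frame}) with $\omega=u$, $A_{12}=A_{21}=1$ and $F(0)=I$, and apply (II). The coefficient of $\zeta^{-1}$ in the logarithmic derivative of $FB$ has entries $f$ and $1/f$, with $f$ holomorphic. Multiplying $FB$ on the right by $\mathrm{diag}(f^{1/2},f^{-1/2})$ makes this coefficient constant. A constant positive right factor then gives $\Phi(0)=I$.

\subsection{Continuity of the conformal factor}

We read $\omega$ from Szeg\H o's extremal problem. For a continuous invertible loop $\Phi$ on $S^1$, let
$$\omega[\Phi]=\log\ \inf_v\ \frac1{2\pi}\int_{S^1}|\Phi v|^2\,|d\zeta| .$$
The infimum is over the functions $v$ with values in $\C^2$, continuous on the closed unit disc and holomorphic inside, such that $v(0)=(1,0)$. Three properties are immediate.
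\begin{itemize}
\item If $G$ is positive, $\omega[\Phi G]=\omega[\Phi]+2\log|G(0)_{11}|$.
\item If $F$ is unitary, $\omega[F]=0$. Hence $\omega[FB]$ is the number $\omega$ of (I).
\item If $\sup|E-I|\leq\delta<1$, then $|\omega[E\Phi]-\omega[\Phi]|\leq-2\log(1-\delta)$. Hence $\omega[\,\cdot\,]$ is continuous for uniform convergence.
\end{itemize}
On the circle $|\zeta|=r$ we use the Banach algebra norm $\|\sum f_j\zeta^j\|_r=\sum|f_j|r^j$.

\begin{lem}\label{small}
Let $\Phi$ and $\Psi_n$ be invertible loops, holomorphic on $\C^*$ and depending continuously on $z$ in a compact set. Suppose that on a circle $|\zeta|=r_n<1$ we have
$$\Psi_n=\Phi\,(I+\delta_n)\,G_n,$$
with $G_n$ positive, $G_n(0)=I$, and $\|\delta_n\|_{r_n}\to0$ uniformly in $z$. Then $\omega[\Psi_n]\to\omega[\Phi]$ uniformly in $z$.
\end{lem}

\pf Let $\pi_-$ be the projection on the negative powers of $\zeta$, which has norm one. For large $n$ the equation $x_n=-\pi_-(\delta_n+x_n\delta_n)$ has a solution with $\|x_n\|_{r_n}\leq2\|\delta_n\|_{r_n}$. The loop $(I+x_n)(I+\delta_n)$ has no negative powers and is close to $I$. So
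$$\tilde G_n=(I+x_n)\Phi^{-1}\Psi_n$$
is positive on $|\zeta|=r_n$, and $\tilde G_n(0)\to I$. This formula extends $\tilde G_n$ holomorphically and invertibly to $|\zeta|\geq r_n$, so $\tilde G_n$ is positive on $S^1$. On $S^1$ we have $\Psi_n=\Phi(I+x_n)^{-1}\tilde G_n$ and $|x_n|\leq\|x_n\|_{r_n}$. The three properties above give the result.\qed

\section{Surfaces of finite type}

\subsection{Definitions and notation}

Let $\cP_g$ be the real vector space of traceless twisted Laurent polynomials
$$\xi=\sum_{j=-1}^{2g-1}\xi_j\zeta^j\qquad\text{such that }\ \zeta^{1-g}\xi\in\mathfrak{su}(2)\ \text{ on }S^1 .$$
If $A=\xi_{-1}$ is invertible, $\xi$ is a constant potential on $\C$, with $\Phi=e^{z\xi}$. We denote by $X_\xi$ the surface (\ref{sym}), which is said to be of finite type. Its conformal factor
$$u_\xi(z)=\log|A_{12}|+\omega[e^{z\xi}]$$
is a continuous function of $(\xi,z)$.

\subsection{Truncation of the formal Killing field}

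\begin{theo}\label{finite}
Let $u$ solve (\ref{sinh}) on a simply connected domain $D$, let $K\subset D$ be compact and let $\delta>0$. For every large $g$ there is $\xi\in\cP_g$, with $A_{12}A_{21}=1$, such that $|u_\xi-u|<\delta$ on $K$.
\end{theo}

\pf We may assume that $K$ is a smooth closed Jordan domain containing $0$. Take a potential $\eta=\zeta^{-1}A+P$ for $u$. The matrix $A$ stays fixed throughout the proof.

\smallskip\noindent\emph{Step 1: polynomial potentials.} Fej\'er means in $\zeta$ and Runge's theorem in $z$ approximate $P$ uniformly on $K\times S^1$ by twisted traceless polynomials. The corresponding maps $\Phi$ converge uniformly there. So we may assume that $P=\sum_{l=0}^dP_l(z)\zeta^l$, where the $P_l$ are polynomials of degree at most $d$. Then $\Phi$ is holomorphic on $\C\times\C^*$, and we work on a disc $|z|\leq R$ containing $K$.

\smallskip\noindent\emph{Step 2: the formal Killing field.} We solve $Y'=[Y,\eta]$ by a formal series $\sum_{j\geq-1}Y_j(z)\zeta^j$ with $Y_{-1}=A$. Split $\mathfrak{sl}_2(\C)=\C A\oplus A^\perp$ for the trace form, and write $Y=Y^{\parallel}+Y^\perp$. The map $\mathrm{ad}_A$ is invertible on $A^\perp$, and the equations are
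$$[A,Y_{j+1}^\perp]=-(Y_j^\perp)'+\sum_l[Y_{j-l},P_l]^\perp,\qquad (Y_j^\parallel)'=\sum_l[Y_{j-l},P_l]^\parallel .$$
The last sum does not involve $Y_j^\parallel$, because $[A,P_0]^\parallel=0$. With $Y_j^\parallel(0)=0$ for $j\geq0$, these equations determine a twisted series. We have $Y_0=P_0$, and $Y_j$ is a polynomial of degree at most $(2d+1)(j+1)$.

Fix $\eps>0$ with $8R|A|\eps<\log2$. For a polynomial $f=\sum f_iz^i$ let $|f|_s=\sum|f_i|s^i$. Then $|f'|_s\leq s^{-1}(\deg f)|f|_s$, and integration multiplies the norm by at most $s$. Fix $s\geq R$ so large that $2(2d+1)\|\mathrm{ad}_A^{-1}\|/s\leq\eps/2$. Put $x_j=|Y_j^\perp|_s$, $y_j=|Y_j^\parallel|_s$ and $N=\eps n$, where $n$ is a large integer. For $0\leq j\leq n$ the equations give
\begin{align*}
x_{j+1}&\leq\tfrac12Nx_j+C_1\max_{-1\leq i\leq j}(x_i+y_i),\\
y_{j+1}&\leq C_1\Big(x_{j+1}+\max_{-1\leq i\leq j}(x_i+y_i)\Big),
\end{align*}
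where $C_1\geq1$ does not depend on $n$ or $j$. Let $C_2=\max(|A|,|P_0|_s)$. If $N\geq6C_1^2$, induction on $j$ gives
\begin{equation}\label{gevrey}
x_j\leq C_2N^j,\qquad y_j\leq2C_1C_2N^j\qquad(0\leq j\leq n+1).
\end{equation}

\smallskip\noindent\emph{Step 3: truncation.} Now let $Y=\sum_{j\leq n}Y_j\zeta^j$, $\xi=Y(0)$ and $r=1/(2N)$. The error $E=Y'-[Y,\eta]$ contains only the powers $\zeta^n,\dots,\zeta^{n+d}$. By (\ref{gevrey}) we have, for $|z|\leq R$ and with $C$ independent of $n$,
$$\|Y-\eta\|_r\leq C,\qquad\|E\|_r\leq CN2^{-n},\qquad\|\eta\|_r\leq2N|A|+C .$$
Gronwall's inequality gives $\|\Phi^{\pm1}\|_r\leq Ce^{2R|A|N}$. Since $(\Phi Y\Phi^{-1})'=\Phi E\Phi^{-1}$, the loop $\Delta=\Phi^{-1}\xi\Phi-Y$ satisfies
$$\|\Delta\|_r\leq CN\,2^{-n}e^{8R|A|\eps n}\longrightarrow0 .$$
The map $\tilde G=\Phi^{-1}e^{z\xi}$ solves $\tilde G'=(Y-\eta+\Delta)\tilde G$, $\tilde G(0)=I$. Let $G$ solve $G'=(Y-\eta)G$, $G(0)=I$. As $Y-\eta$ contains only strictly positive powers of $\zeta$, the loop $G$ is positive and equals $I$ at $\zeta=0$. The norms $\|G^{\pm1}\|_r$ are bounded, so $\|\tilde GG^{-1}-I\|_r\to0$. By Lemma~\ref{small}, $\omega[e^{z\xi}]\to\omega[\Phi]$ uniformly on $|z|\leq R$.

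\smallskip\noindent\emph{Step 4: reality.} Fix one such $\xi$. For large $g$,
$$\xi^{[g]}=\xi-\zeta^{2g-2}\,\xi(1/\bar\zeta)^*$$
belongs to $\cP_g$ and begins with $\zeta^{-1}A$. We have $\|\xi^{[g]}-\xi\|_{1/2}\to0$ as $g\to\infty$. Lemma~\ref{small}, with $G=I$, gives $\omega[e^{z\xi^{[g]}}]\to\omega[e^{z\xi}]$ uniformly on $|z|\leq R$.\qed

\section{Spectral curves}

\subsection{Definitions and notation}

Let $\cR_n$ be the real vector space of polynomials $f(\lambda)$ of degree at most $n$ such that $\lambda^{-n/2}f$ is real on $S^1$. Its dimension is $n+1$, and $f$ has degree $n$ exactly when $f(0)\neq0$. To $\xi\in\cP_g$ we associate
$$a=\zeta^2\det\xi\in\cR_{2g},\qquad a(0)=-A_{12}A_{21},\qquad\lambda^{-g}a\geq0\ \text{ on }S^1 .$$
Let $\cH_g$ be the set of positive multiples of the polynomials $\prod_{j=1}^g(\lambda-\lambda_j)(1-\bar\lambda_j\lambda)$, where the $\lambda_j$ are distinct and $0<|\lambda_j|<1$. It is a connected open subset of $\cR_{2g}$.

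\begin{lem}\label{subm}
The $\xi\in\cP_g$ with $a\in\cH_g$ form a dense open set, on which $\xi\mapsto a$ is a submersion.
\end{lem}

\pf Let $\alpha(\lambda)$, $\zeta^{-1}\beta(\lambda)$, $\zeta^{-1}\gamma(\lambda)$ be the entries $11$, $12$, $21$ of $\xi$, so that $a=-\lambda\alpha^2-\beta\gamma$. We have $a\in\cH_g$ exactly when $a(0)\neq0$ and the roots of $a$ are simple. This is the non-vanishing of a real polynomial on $\cP_g$. It holds for $\alpha=0$, $\beta=\prod(\lambda-\lambda_j)$, which proves the density.

If $a\in\cH_g$, then $\beta$ and $\gamma$ have degree $g$, and their greatest common divisor $e$ is prime to $\lambda\alpha$. After complexification, the differential is
$$-2\lambda\alpha\dot\alpha-\beta\dot\gamma-\gamma\dot\beta,\qquad\deg\dot\alpha\leq g-1,\quad\deg\dot\beta,\ \deg\dot\gamma\leq g .$$
The last two terms give all multiples of $e$ of degree at most $2g$. The first gives all residues modulo $e$.\qed

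For $a\in\cH_g$, consider the curve $y^2=\lambda a(\lambda)$, of genus $g$, and the differentials
$$\Theta_b=\frac{b(\lambda)\,d\lambda}{i\lambda y},\qquad b\in\cR_{g+1}.$$
They are odd under $y\mapsto-y$. Their only poles are double poles without residue over $0$ and $\infty$. The reflection $(\lambda,y)\mapsto(1/\bar\lambda,\bar\lambda^{-g-1}\bar y)$ fixes the points over $S^1$ and pulls $\Theta_b$ back to its conjugate. In particular $\Theta_b$ is real along $S^1$.

Join each $\lambda_j$ to $1/\bar\lambda_j$ by a cut in $\C^*$ which is symmetric in $S^1$ and meets it at a single point $e_j$, the cuts being disjoint. The period of $\Theta_b$ around the $j$-th cut is $\pm4i\,\mathrm{Im}\int_{e_j}^{\lambda_j}\Theta_b$. We put
$$\cB_a=\{b\in\cR_{g+1}\ /\ \text{the periods of $\Theta_b$ around the $g$ cuts vanish}\}.$$
If $b(0)=0$, then $\Theta_b$ is holomorphic, and such a differential is determined by these $g$ periods. Hence $\cB_a$ has dimension two, depends analytically on $a$, and $b\mapsto b(0)$ maps it isomorphically onto $\C$.

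Let $o$ and $o'$ be the two points over $\lambda=1$. Let $\ell_0$ be the unit circle. For $1\leq j\leq g$, let $\ell_j$ be the loop which runs from $1$ to $e_j$ along $S^1$, follows the cut, turns once around $\lambda_j$ and comes back. Let $\Pi_j(b)$ be the integral of $\Theta_b$ along the lift of $\ell_j$ starting at $o$. For $b\in\cB_a$ these $g+1$ numbers are real.

The $\ell_j$ and their reflections generate the fundamental group of $\C^*\smallsetminus a^{-1}(0)$. Therefore, \emph{for $b\in\cB_a$, the integral of $\Theta_b$ along any path from $o$ to $o$ or to $o'$ is an integer combination of the $\Pi_j(b)$}. It follows that $\cB_a$ consists of the $b$ for which all periods are real, and does not depend on the cuts.

Finally we define one more real number,
$$\Pi_{g+1}(b)=b(1)\ \text{ if }\M=\R^3,\qquad\Pi_{g+1}(b)=\int_o^{o_*}\Theta_b\ \text{ if }\M=S^3 .$$
The last integral is taken along a lift of an arc of $S^1$ from $1$ to $\lambda_*$.

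\subsection{Closing conditions}

The following criterion is classical (cf. \cite{Hi}, \cite{Bo}).

\begin{prop}\label{close}
Let $\xi\in\cP_g$ with $a\in\cH_g$. Suppose that $\cB_a$ has a basis whose two elements satisfy $\Pi_0,\dots,\Pi_g\in2\pi\Z$, together with $\Pi_{g+1}=0$ if $\M=\R^3$, or $\Pi_{g+1}\in2\pi\Z$ if $\M=S^3$. Then $X_\xi$ is doubly periodic.
\end{prop}

\pf Let $b$ be one of the two elements, and put $p=\int_o\Theta_b$. The function $e^{ip}$ is single valued, and $y\mapsto-y$ changes it into its inverse. The eigenvalues of $\xi$ are $\pm i\nu$, with $\nu=y/\lambda$. So
$$M=\cos p\ I+\frac{\sin p}{\nu}\,\xi$$
is a twisted loop, holomorphic on $\C^*$, which commutes with $\xi$ and lies in $SU(2)$ on $S^1$.

Let $\tau=2ib(0)/a(0)$. Then $p-\tau\nu$ is holomorphic at the point over $0$. The value of $e^{i(p-\tau\nu)}$ there is its own inverse, hence equals $\pm1$. Thus
$$G=e^{-\tau\xi}M=\cos(p-\tau\nu)\,I+\frac{\sin(p-\tau\nu)}{\nu}\,\xi$$
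is positive, with $G(0)=\pm I$. From $e^{(z+\tau)\xi}=Me^{z\xi}G^{-1}$ and the uniqueness in (I) we get $F(z+\tau)=\pm MF(z)$.

We have $M=I$ at $\zeta=1$. In $\R^3$ the condition $b(1)=0$ gives $\partial_\zeta M=0$ there as well. In $S^3$ the last condition gives $M=I$ at $\zeta=e^{2i\theta}$. By (\ref{sym}), $\tau$ is a period of $X_\xi$. The two elements of the basis give periods which are independent over $\R$.\qed

\subsection{General curves}

\begin{prop}\label{generic}
Let $g\geq2$. For $a$ in a dense open subset of $\cH_g$, a basis $b_1,b_2$ of $\cB_a$ has the following properties:
\begin{description}
\item[(G1)] $b_1$ and $b_2$ have no common root;
\item[(G2)] $b_1b_2'-b_1'b_2$ does not vanish at $\lambda=1$;
\item[(G3)] there are no complex polynomials $h_1,h_2$ of degree at most $g-1$ such that $h_1b_2-h_2b_1=a$.
\end{description}
\end{prop}

\pf These properties do not depend on the choice of a complex basis of $\cB_a\otimes\C$. Together they say that a resultant, a Wronskian and the determinant of the $2g+1$ polynomials $\lambda^jb_1,\lambda^jb_2$ $(j<g)$, $a$ are non-zero. For the basis with $b_1(0)=1$ and $b_2(0)=i$, these are analytic functions on the connected manifold $\cH_g$. So one example is enough.

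Take $a=-\lambda^{2g}+2\lambda^g\cosh L-1$ with $L>0$, and radial cuts. Consider
$$b_+=1+\gamma\lambda^g,\qquad b_-=\lambda(\lambda^g+\gamma).$$
By the rotational symmetry, their periods around all the cuts vanish if those around the positive real cut do. Put $\lambda^g=e^v$, $s=1/(2g)$ and $d\mu=dv/\sqrt{\cosh L-\cosh v}$ on $[-L,L]$. Both conditions reduce to
$$-\gamma=\frac{\int\cosh((\frac12+s)v)\,d\mu}{\int\cosh((\frac12-s)v)\,d\mu}.$$
With this value, $b_\pm$ is a basis of $\cB_a\otimes\C$, and $1<-\gamma<\cosh L$.

A common root would force $\gamma^2=1$, so (G1) holds. The Wronskian at $1$ is $(1+\gamma)(g+1-(g-1)\gamma)$, so (G2) holds. Suppose finally that $h_1b_--h_2b_+=a$. Keep only the monomials which are powers of $x=\lambda^g$. We get
$$m_1\,x(x+\gamma)-m_2(1+\gamma x)=-x^2+2x\cosh L-1$$
for two constants $m_1,m_2$. Then $m_1=-1$, $m_2=1$ and $-\gamma=\cosh L$, a contradiction.\qed

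\subsection{Variation of the periods}

\begin{theo}\label{whitham}
Let $\xi\in\cP_g$ with $a\in\cH_g$, and let $b_1,b_2$ be a basis of $\cB_a$. If $\M=S^3$, assume (G1) and (G3). If $\M=\R^3$, assume that
\begin{equation}\label{gcd}
\gcd(b_1,b_2)=\lambda-1 .
\end{equation}
Then $\xi$ is a limit of elements of $\cP_g$ whose surfaces are doubly periodic.
\end{theo}

\pf The triples $(a,b_1,b_2)$ with $b_i\in\cB_a$ form a manifold of dimension $2g+5$. Near our point it carries the map
$$\Pi=\big(\Pi_j(b_i)\big)_{0\leq j\leq g+1,\ i=1,2}\ \in\R^{2g+4}.$$
We show that the kernel of $d\Pi$ has dimension at most one, so that $\Pi$ is a submersion. This will be enough. Indeed, there are then arbitrarily close triples with $\Pi\in2\pi\Q^{2g+4}$ and, in the case of $\R^3$, with $b_1(1)=b_2(1)=0$ still. Integer multiples of the $b_i$ satisfy Proposition~\ref{close}, and Lemma~\ref{subm} lifts the new polynomial $a$ to an element close to $\xi$.

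Let $(\dot a,\dot b_1,\dot b_2)$ be in the kernel. The derivative of $\Theta_{b_i}$ at fixed $\lambda$ is
$$\dot\Theta_i=\Big(\dot b_i-\frac{b_i\dot a}{2a}\Big)\frac{d\lambda}{i\lambda y}.$$
Its integral along every path from $o$ to $o$ or $o'$ is zero. So $\int_o\dot\Theta_i$ is an odd meromorphic function, with at most simple poles at the branch points. We can write it $h_i/(iy)$, where $h_i$ is a polynomial of degree at most $g+1$ and $h_i(1)=0$. Differentiation gives
\begin{equation}\label{wh}
2\lambda a\,h_i'-(a+\lambda a')h_i=2a\,\dot b_i-\dot a\,b_i .
\end{equation}
At a root of $a$ this reads $\lambda a'h_i=\dot ab_i$. Hence
$$h_1b_2-h_2b_1=Sa,\qquad\deg S\leq2 .$$

Suppose $\M=S^3$. The vanishing of the derivative of $\Pi_{g+1}$ gives $h_i(\lambda_*)=0$. So $h_i=(\lambda-1)(\lambda-\lambda_*)\tilde h_i$ with $\deg\tilde h_i\leq g-1$. Since $a$ has no root on $S^1$, the polynomial $\tilde h_1b_2-\tilde h_2b_1$ is a constant multiple of $a$. It is zero by (G3). The $b_i$ are coprime of degree $g+1$, so $h_1=h_2=0$.

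Suppose $\M=\R^3$. Then $b_i(1)=\dot b_i(1)=h_i(1)=0$, and (\ref{wh}) gives $h_i'(1)=0$. So $S$ has a triple zero at $1$, and $S=0$. The polynomials $b_i/(\lambda-1)$ are coprime of degree $g$, while the $h_i/(\lambda-1)^2$ have degree at most $g-1$. Again $h_1=h_2=0$.

In both cases (\ref{wh}) becomes $2a\dot b_i=\dot ab_i$. At each root of $a$ one of the $b_i$ is non-zero, so $\dot a$ vanishes there. Thus $(\dot a,\dot b_1,\dot b_2)$ is proportional to $(2a,b_1,b_2)$.\qed

\section{Adding two handles}

In $\R^3$ the closing conditions require $b(1)=0$ for all $b\in\cB_a$, which is incompatible with (G1). However, $\xi$ and $(1-\lambda)^2\xi$ define the same conformal factor, and the second has a quadruple root of $a$ at $\lambda=1$. We separate these four roots so as to obtain (\ref{gcd}).

\subsection{An elliptic curve}

For real $x$ and $m$, put $\tk=\kappa-x$ and consider the curve
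$$w^2=(\tk^2+m)^2+1 .$$
Join its conjugate branch points by two vertical cuts, one on each side of the line $\mathrm{Re}\,\tk=0$, and take the branch $w\sim\kappa^2$ at infinity. Call a polynomial $f(\kappa)$ \emph{normalized} if the periods of $f\,d\kappa/w$ around both cuts vanish.

The two periods of $(v_1\kappa+v_0)\,d\kappa/w$ determine $v_0$ and $v_1$. Indeed their sum is $2\pi iv_1$, and a holomorphic differential on an elliptic curve has non-zero periods. So a polynomial can be normalized in exactly one way by changing its terms of degree $0$ and $1$.

Since $dw=2\tk(\tk^2+m)\,d\kappa/w$, the cubic $\tk(\tk^2+m)$ is normalized. The differential $(\tk^2-\chi)\,d\kappa/w$ has no residue at infinity, so $\tk^2-\chi$ is normalized for one value $\chi=\chi(m)$.

\begin{lem}\label{eight}
The function $\chi$ is real and continuous, and there are $0<m_-<m_+$ with $\chi(m_-)>0>\chi(m_+)$.
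\end{lem}

\pf Around one cut we have $\chi\oint d\kappa/w=\oint(\tk^2/w-1)\,d\kappa$. Both integrands are $O(\kappa^{-2})$, so the contour can be moved to the line $\tk=iv$, where $w=-\sqrt{(v^2-m)^2+1}$. We obtain
$$-\chi(m)\int_\R\frac{dv}{|w|}=J(m):=\int_\R\Big(\frac{v^2}{\sqrt{(v^2-m)^2+1}}-1\Big)dv .$$
Clearly $J(0)<0$, so $J<0$ for small $m$. For $m\geq1$ the integrand is non-negative where $v^2\geq m$. Keeping the term $-1$ on $v^2\leq2m$, and the other term on $m\leq v^2\leq2m$, we find
$$J(m)\geq\sqrt m\ \mathrm{arsinh}\,m-2\sqrt{2m}.$$
This is positive for large $m$.\qed

Fix $x_0>0$ with $x_0^2<\chi(m_-)$. From now on $(x,m)$ ranges over the rectangle $\Omega=[-x_0,x_0]\times[m_-,m_+]$.

\subsection{Insertion in the spectral curve}

\begin{theo}\label{handles}
Let $\xi_0\in\cP_g$, and suppose that its polynomial $a_0\in\cH_g$ satisfies (G1) and (G2). Then $(1-\lambda)^2\xi_0$ is a limit of elements of $\cP_{g+2}$ whose polynomials lie in $\cH_{g+2}$ and satisfy (\ref{gcd}).
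\end{theo}

\pf Put $\lambda=(1+it)/(1-it)$, so that $\lambda=1$ is $t=0$ and $S^1$ is the real axis. The map $f\mapsto\hat f(t)=(1-it)^nf(\lambda)$ identifies $\cR_n$ with the real polynomials in $t$ of degree at most $n$. It is compatible with products, and
$$\Theta_b=\frac{2\,\hat b\,dt}{(1+t^2)^{3/2}\,\hat a^{1/2}} .$$
All limits below are taken as $\eps\to0$ and are uniform on $\Omega$.

\smallskip\noindent\emph{Step 1: the family of curves.} Choose $\xi_1\in\cP_{g+2}$ whose value at $\zeta=1$ is orthogonal to that of $\xi_0$ in $\mathfrak{su}(2)$ and has the same length. Define $R\in\cR_2$ by $\hat R=(t-\eps x)^2+\eps^2m$, and put
$$\xi=-4\,(R\,\xi_0+\eps^2\xi_1)\in\cP_{g+2}.$$
Since $R\to-(1-\lambda)^2/4$, we have $\xi\to(1-\lambda)^2\xi_0$. The polynomial of $\xi$ is
$$a=16\,(R^2a_0+2\eps^2R\,e+\eps^4a_1),$$
where $e\in\cR_{2g+2}$ and $a_1\in\cR_{2g+4}$ are fixed, $e(1)=0$ and $a_1(1)=a_0(1)$. Consequently
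\begin{equation}\label{scales}
a\longrightarrow(1-\lambda)^4a_0,\qquad\eps^{-4}\,\hat a(\eps\kappa)\longrightarrow16\,a_0(1)\,w^2 .
\end{equation}
So for small $\eps$ we have $a\in\cH_{g+2}$, with $2g$ roots near those of $a_0$ and four roots near $\eps$ times the branch points of $w$. We use $g$ \emph{outer} cuts close to fixed cuts for $a_0$ which avoid $\lambda=1$, and two \emph{inner} cuts, which are vertical segments in the $t$-plane.

\smallskip\noindent\emph{Step 2: a basis of $\cB_a$.} Write $b\in\cR_{g+3}$ as
$$\hat b=t^2\hat f(t)+\eps v_1t+\eps^2v_0,\qquad f\in\cR_{g+1},\quad v_0,v_1\in\R ,$$
so that $\eps^{-2}\hat b(\eps\kappa)=\kappa^2\hat f(\eps\kappa)+v_1\kappa+v_0$. The periods around the cuts are linear forms in $(f,v_0,v_1)$. By (\ref{scales}), up to constant factors:
\begin{itemize}
\item the outer periods converge to the periods of $\Theta_f$ on the curve of $a_0$;
\item the inner periods, divided by $\eps$, converge to those of $(\hat f(0)\kappa^2+v_1\kappa+v_0)\,d\kappa/w$.
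\end{itemize}
The limiting system has full rank $g+2$. Hence $\cB_a$ converges, in these coordinates, to the plane defined by
$$f\in\cB_{a_0},\qquad\hat f(0)\kappa^2+v_1\kappa+v_0=\hat f(0)\,(\tk^2-\chi(m)).$$
By (G2), $\cB_{a_0}$ has a basis $f_1,f_2$ with $\hat f_1(0)=1$, $\hat f_2(0)=0$ and $\hat f_2'(0)=1$. We obtain a basis $b_1,b_2$ of $\cB_a$, continuous in $(x,m)$, whose components $f$ converge to $f_1$ and $f_2$. In particular
\begin{equation}\label{b1}
\eps^{-2}\,\hat b_1(\eps\kappa)\longrightarrow\tk^2-\chi(m).
\end{equation}

Subtracting a small multiple of $b_1$, we arrange that the component $f$ of $b_2$ satisfies $\hat f(0)=0$ exactly. Then $\kappa^2\hat f(\eps\kappa)/\eps\to\kappa^3$. The two inner conditions form a uniformly invertible system for $(v_0/\eps,v_1/\eps)$. Therefore $\eps^{-3}\hat b_2(\eps\kappa)$ converges to the normalized monic cubic with no term in $\kappa^2$, which is
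$$\tk(\tk^2+m)+3x\,(\tk^2-\chi(m)).$$
Replacing $b_2$ by $b_2-3\eps x\,b_1$, we get
\begin{equation}\label{b2}
\eps^{-3}\,\hat b_2(\eps\kappa)\longrightarrow\tk(\tk^2+m).
\end{equation}
On the fixed scale we still have
\begin{equation}\label{outer}
b_i\longrightarrow-\tfrac14(1-\lambda)^2f_i\qquad(i=1,2).
\end{equation}

\smallskip\noindent\emph{Step 3: the common root.} At $\kappa=0$, (\ref{b1}) and (\ref{b2}) give
$$\big(\eps^{-2}b_1(1),\ \eps^{-3}b_2(1)\big)\longrightarrow\big(x^2-\chi(m),\ -x(x^2+m)\big).$$
The first component of the limit has opposite strict signs on the sides $m=m_\pm$ of $\Omega$, and the second on the sides $x=\pm x_0$. By the Poincar\'e--Miranda theorem, for each small $\eps$ there is a point of $\Omega$ at which $b_1(1)=b_2(1)=0$. Along a sequence $\eps\to0$ these points converge to some $(0,m_0)$, with $m_0>0$ and $\chi(m_0)=0$.

It remains to exclude other common roots. By (\ref{outer}) and (G1), common roots can accumulate only at $\lambda=1$, and $b_1$ has exactly two roots near $1$. The limit in (\ref{b1}) is now $\kappa^2$, so both of them satisfy $t/\eps\to0$. The limit in (\ref{b2}) is $\kappa(\kappa^2+m_0)$. So in the disc $|t|\leq\eps\sqrt{m_0}/2$ the only root of $b_2$ is $t=0$, and it is simple. This proves (\ref{gcd}).\qed

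\section{The closure of the set of tori}

\begin{theo}\label{main}
Let $\Sigma$ be a simply connected non-compact Riemann surface, and let $X\colon\Sigma\to\M$ be a conformal immersion of constant mean curvature $H\geq0$, where $\M=\R^3$ or $S^3$. Then $X$ is a limit of tori if and only if its Hopf differential $Q$ is zero or univalent. If this holds and $c+H^2>0$, the tori can be chosen with mean curvature $H$.
\end{theo}

\pf Suppose that $X$ is a limit of tori and that $Q\not\equiv0$. Lift the maps $\varphi_n$ to injective maps into $\C$. A holomorphic quadratic differential on a torus is constant, so $Q=\lim q_n\,d\varphi_n^2$ with constants $q_n$, which are non-zero for large $n$. By Hurwitz's theorem $Q$ has no zero. After choosing signs and additive constants, the injective functions $q_n^{1/2}\varphi_n$ converge to a primitive of $Q^{1/2}$. This primitive is injective, again by Hurwitz's theorem.

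For the converse, assume first that $Q$ is univalent and $c+H^2>0$. We identify $\Sigma$ with a plane domain $D\ni0$ on which $Q=k\epsilon\,dz^2$. Then $\mathrm I=4k^2e^{2u}|dz|^2$, where $u$ solves (\ref{sinh}). Fix a compact set $K\subset D$.

By Theorem~\ref{finite}, $u$ is approximated on $K$ by $u_\xi$ with $\xi\in\cP_g$, $g\geq2$. By Lemma~\ref{subm} and Proposition~\ref{generic}, a small change of $\xi$ gives (G1), (G2) and (G3).
\begin{itemize}
\item If $\M=S^3$, Theorem~\ref{whitham} provides elements close to $\xi$ with doubly periodic surfaces.
\item If $\M=\R^3$, note that $e^{z(1-\lambda)^2\xi}=e^{z\xi}\,e^{z(\lambda^2-2\lambda)\xi}$, and that the last factor is positive and equals $I$ at $\zeta=0$. So $(1-\lambda)^2\xi$ has the same $A$ and the same conformal factor as $\xi$. Theorem~\ref{handles}, followed by Theorem~\ref{whitham} in genus $g+2$, provides elements close to $(1-\lambda)^2\xi$ with doubly periodic surfaces.
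\end{itemize}
In both cases we have a doubly periodic immersion of mean curvature $H$ whose data (\ref{data}) are arbitrarily close on $K$ to those of $X$. For a suitable sublattice $\Gamma$ of its periods, $K$ embeds in $\C/\Gamma$. We conclude by exhausting $D$ and using Section~1.1.

There remain the cases where $Q\equiv0$ or $c+H^2=0$. Identify $\Sigma$ with a plane domain on which $Q=q\,dz^2$ with $q$ constant, and exhaust it by a continuous increasing family of smooth Jordan domains. The Dirichlet eigenvalues of the linearization of (\ref{gauss}) are strictly monotone along this family. So the linearized Dirichlet problem is invertible on all but countably many of these domains. On such a domain the implicit function theorem gives solutions of (\ref{gauss}) close to $w$ for all constants $(q',H')$ close to $(q,H)$. Take $q'\neq0$, and take $H'=H$ if $c+H^2>0$, or $H'>0$ otherwise. The resulting surfaces are limits of tori by the first case, and a diagonal argument ends the proof.\qed

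\begin{cor}
Let $c+H^2>0$. On a surface of mean curvature $H$ in $\M$, every point which is not an umbilic has a neighbourhood which is a limit of tori of mean curvature $H$. Consequently, a closed condition on jets of some finite order which holds at all points of all these tori holds at all points of all surfaces of mean curvature $H$.
\end{cor}

\pf Near such a point $Q$ is univalent. These points are dense unless $Q\equiv0$, and Theorem~\ref{main} covers that case too.\qed

\begin{rem}{\em
Limits of rescaled CMC tori have been studied in \cite{CKKS2}. By Theorem~\ref{main}, every simply connected minimal surface of $\R^3$ with univalent Hopf differential is such a limit. Examples are the whole helicoid and the whole of Enneper's surface. Our proof gives no bound on the area or on the spectral genus of the tori.}
\end{rem}

\section{$\omega_I$-isotropic, $\rho$-harmonic tori}

\subsection{The linear equation}

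Let $E$ be a Euclidean space with two anticommuting orthogonal complex structures $j_1,j_2$. Then $\mathbf i=j_1j_2$ is a complex structure which anticommutes with $j_1$, and $\mathbf i\,j_1=j_2$. We consider the conformal immersions into $E$ which satisfy, in a conformal coordinate $x+iy$,
\begin{equation}\label{hsl}
X_y=e^{\beta\mathbf i}j_1X_x,\qquad\beta\ \text{harmonic with values in }\R/2\pi\Z .
\end{equation}
Two cases interest us.
\begin{itemize}
\item Let $E=\C^2$, $j_1(z_1,z_2)=(-\bar z_2,\bar z_1)$ and $j_2=ij_1$. The solutions are the Hamiltonian stationary Lagrangian surfaces, and $\beta$ is the Lagrangian angle (cf. \cite{HR}).
\item Let $E=\oct$, and let $j_1,j_2$ be the left multiplications by the basis elements $e_6,e_7$. The solutions are the $\omega_I$-isotropic, $\rho$-harmonic surfaces of \cite{Kh} for $I=\{1,\dots,5\}$, with $\rho=\cos\beta\,e_6+\sin\beta\,e_7$.
\end{itemize}
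We define limits of tori as in Definition~\ref{limit}, the tori being solutions of (\ref{hsl}). H\'elein and Romon \cite{HR} showed that in $\C^2$ these tori are given by finite Fourier sums. Since the equation is linear once $\beta$ is known, the argument is much shorter than for CMC surfaces.

\subsection{Approximation}

\begin{theo}
Let $X\colon\Sigma\to E$ be an immersion satisfying (\ref{hsl}), with $\Sigma$ simply connected and non-compact. Let $\beta^*$ be a harmonic conjugate of a real lift of $\beta$. Then $X$ is a limit of tori if and only if $\beta+i\beta^*$ is constant or injective.
\end{theo}

\pf On a torus the holomorphic form $d\beta+i\,d\beta^*$ is constant. So necessity follows from Hurwitz's theorem, as in Theorem~\ref{main}.

Conversely, identify $\Sigma$ with a plane domain on which $\beta=\beta_0+2\mu x$, with $\mu=1$ or $0$. Put $j=e^{\beta_0\mathbf i}j_1$, $X=e^{\mu x\mathbf i}V$ and $S_\mu=j(\partial_x+\mu\mathbf i)$. Equation (\ref{hsl}) becomes $(\partial_y-S_\mu)V=0$, and
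$$(\partial_y-S_\mu)(\partial_y+S_\mu)=\Delta+\mu^2 .$$
On a relatively compact Jordan domain, solve $(\Delta+\mu^2)Z=V$ by convolution with a fundamental solution, and put $W=(\partial_y-S_\mu)Z$. Then
$$V=(\partial_y+S_\mu)W,\qquad(\Delta+\mu^2)W=0 .$$
Conversely, every solution $W$ of the last equation gives a solution $V$.

Suppose $\mu=1$. By Malgrange's theorem \cite{Ma}, a solution of a homogeneous elliptic equation with constant coefficients on a simply connected plane domain is a $C^\infty_{loc}$ limit of entire solutions. An entire solution of $(\Delta+1)W=0$ expands in the Bessel functions $J_n(r)e^{in\phi}$, and these are averages of plane waves $e^{i(k_1x+k_2y)}$ over the circle $k_1^2+k_2^2=1$. Rational points are dense on this circle. So $W$ is a limit of finite real sums of plane waves with rational frequencies. For such a sum, $e^{x\mathbf i}(\partial_y+S_1)W$ and $e^{\beta\mathbf i}$ are periodic for a common square lattice.

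Suppose $\mu=0$. Then $W$ is a limit of harmonic polynomials. For $n\geq0$ we have $n!\,(2/\mu')^nJ_n(\mu'r)e^{in\phi}\to r^ne^{in\phi}$ as $\mu'\to0$. So $X$ is a limit of solutions with $\mu'>0$, which after a dilation of the coordinate are covered by the first case.

We have obtained doubly periodic solutions $\tilde X$ close to $X$, with some $\mu>0$. They must still be made into immersions of the whole torus. For $v\in E$ let
$$X^v=e^{\mu x\mathbf i}(\partial_y+S_\mu)(v\cos\mu y)=\mu\,e^{\mu x\mathbf i}\,(-\sin\mu y+\cos\mu y\ j\mathbf i)\,v .$$
This is a solution with the same $\beta$, periodic for the same lattice. At each point, $v\mapsto\partial_xX^v=\mu\mathbf iX^v$ is invertible. The vectors $v$ for which $\partial_x(\tilde X+X^v)$ has a zero therefore form a smooth image of a two-dimensional torus. This set has measure zero, since $\dim E\geq4$. For any small $v$ outside it, $\tilde X+X^v$ is an immersed torus satisfying (\ref{hsl}) and close to $X$.\qed

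\end{document}
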